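\documentclass[11pt]{amsart}
\usepackage[left=1.2in,right=1.2in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}
\newtheorem{Def}{Definition}
\newtheorem{Lm}{Lemma}
\newtheorem{Prop}[Lm]{Proposition}
\newtheorem{Rk}{Remark}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\cC{\mathcal C}
\def\cE{\mathcal E}
\def\cB{\mathcal B}
\def\cP{\mathcal P}
\def\cX{\mathcal X}
\def\eps{\varepsilon}

\title{Almost Every Orbit Escapes in a Restricted Four-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct bounded solutions of the Newtonian three-body problem in whose field almost every massless particle in $\R^3$ comes from infinity and leaves to infinity with positive speed. Two primaries have equal masses and their double collisions are regularized. The third primary may be arbitrarily light. In this restricted four-body problem the escaping orbits contain an open dense set, as in the question of Birkhoff and Herman, and the oscillatory orbits have measure zero, as in Kolmogorov's conjecture. The instability is produced by a heteroclinic cycle of the primaries through triple collision. The proof uses no computer assistance.
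\end{abstract}
\maketitle

\section{Introduction}

This paper presents a restricted four-body problem in which almost every orbit escapes. The primaries are two stars of masses $m_1=m_2=1$ and a planet of mass $m_3=m$. With $M=2+m$, they form the isosceles triangle
\[
Q_1=(x,-my/M,0),\qquad Q_2=(-x,-my/M,0),\qquad Q_3=(0,2y/M,0),
\]
and Newton's equations read
\begin{equation}\label{eq:iso}
\ddot x=-\frac1{4x^2}-\frac{mx}{(x^2+y^2)^{3/2}},\qquad \ddot y=-\frac{My}{(x^2+y^2)^{3/2}} .
\end{equation}
We fix their energy to be $-1$. A double collision ($x=0$, $y\ne0$) is continued as an elastic bounce, which is the usual regularization. The fourth body, the asteroid, is massless and moves in space:
\begin{equation}\label{eq:ast}
\dot q=p,\qquad \dot p=\nabla U(q,t),\qquad U(q,t)=\sum_{i=1}^3\frac{m_i}{|q-Q_i(t)|},\qquad z=(q,p)\in\R^6 .
\end{equation}
A solution is \emph{hyperbolic} in the future (past) if it exists for all $t\ge0$ ($t\le 0$) and $p(t)$ has a nonzero limit.

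Our starting point is the work of Xue \cite{Xue}. He applied the mechanism of Gelfreich--Turaev \cite{GT} and de la Llave to a restricted planar four-body problem. Assuming a transversality condition, he found an orbit of the asteroid whose energy crosses a fixed interval. One would like to know whether such growth can go on until escape, and whether it can be typical. We show that both can happen.

\begin{Thm}\label{Thm:main}
There is $m_0>0$ such that the following holds for every transcendental $m\in(0,m_0)\cup[10,55/4)$. There are uncountably many isosceles triangles such that, if the primaries are released from rest at the vertices, then
\begin{enumerate}
\item[(a)] their motion is defined and bounded for all $t\in\R$, with no triple collision;
\item[(b)] the initial conditions of \eqref{eq:ast} that are hyperbolic both in the past and in the future form an open set of full Lebesgue measure in $\R^6$.
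\end{enumerate}
\end{Thm}

Thus almost every asteroid, however negative its energy, gains enough energy to leave. This includes tight satellites of each primary and distant, nearly circular orbits around the whole system. The bounded, oscillatory, parabolic and collision orbits together form a closed null set.

The phenomenon is generic in a natural class of motions of the primaries. Let $r^2=\sum m_i|Q_i|^2$ and fix $R>(1+4m)/\sqrt2$. Consider the states whose forward motion stays in $\{r<R\}$ and ends in triple collision, and let $\cX_R$ be their closure in the regularized energy level.

\begin{Thm}\label{Thm:generic}
Let $m$ be as in Theorem \ref{Thm:main}. For a residual set of states in $\cX_R$, the motion of the primaries is defined and bounded for all $t\geq0$, and almost every solution of \eqref{eq:ast} is hyperbolic in the future.
\end{Thm}

\begin{Rk}
We comment on the scope of the theorems.
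\begin{itemize}
\item The proof works for every transcendental $m<55/4$ that satisfies condition \eqref{eq:C} below. We verify \eqref{eq:C} by hand in the stated range. Sim\'o's numerical study \cite{Simo} indicates that it holds for $m<0.378$ and for $m>2.662$.
\item Our motions of the primaries are special: they pass arbitrarily close to triple collision. We claim nothing about Lebesgue typical primaries, or about the unrestricted problem.
\item We do not estimate the escape time. The theorems say nothing about the null set of asteroids moving in the plane of the primaries.
\end{itemize}
\end{Rk}

Birkhoff \cite{Bir} asked whether the escaping motions of the three-body problem are dense. Herman \cite{Her} restated this for $N$ bodies and called it the oldest open question in dynamical systems; see also \cite[Problem 7]{ACS}. A conjecture attributed to Kolmogorov says that oscillatory motions have measure zero, and Alekseev asked whether collision orbits can be dense in an open set \cite{Ale,GK,GKZ}. Theorem \ref{Thm:main} answers the analogues of all three questions for \eqref{eq:ast}: yes, yes and no. To our knowledge, it gives the first spatial restricted problem with bounded primaries in which escape is known to be dense. By contrast, the circular restricted three-body problem has open sets of bounded orbits inside its Hill regions.

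Since Arnold's example \cite{Arn}, unstable orbits have been constructed in many models of celestial mechanics. We mention \cite{DKRS,CG} for the elliptic restricted problem, \cite{CFG} for the planetary four-body problem, and the blenders of \cite{GP}. Unbounded growth of angular momentum in the elliptic restricted problem is announced in \cite{HW}, and stochastic behavior along a resonance is studied in \cite{GKMR}. These works construct special orbits or special measures. Here the primaries are special, and the conclusion holds for almost every asteroid.

Section \ref{sec:mech} describes the mechanism. Section \ref{sec:conf} collects the basic facts about the primaries and the asteroid. Section \ref{sec:cycle} studies the heteroclinic cycle, and Section \ref{sec:exp} computes its effect on the asteroid. Section \ref{sec:proof} verifies the nondegeneracy conditions and proves the theorems. The appendix verifies \eqref{eq:C}.

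\section{A brief description of the mechanism}\label{sec:mech}

In \cite{GT,Xue} the accelerated particle travels around a heteroclinic cycle, and its own itinerary has to be chosen. This restricts its initial condition to a thin set. We let the primaries travel around the cycle instead, and leave the asteroid free.

Our cycle contains Euler's collinear solution, which is ejected from triple collision and falls back into it. A close passage by triple collision expands by an arbitrarily large factor in an arbitrarily short time. As a result, true solutions follow prescribed sequences of ejection--collision orbits with any accuracy. This picture is due to Devaney, Moeckel and Sim\'o \cite{Dev,Moe,Simo,SM}.

We choose the sequence at random and let $h(z)$ be the probability that the asteroid $z$ never escapes. As in Kakutani's random ergodic theorem \cite{Kak}, $h$ is invariant under each of the maps involved. The main step is to deduce that $h=0$.

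For this we expand the asteroid's map in the deviation $c$ of the primaries from Euler's solution. We have no formula for the Taylor coefficients. However, resonances at triple collision produce two explicit logarithmic terms. The term of order $|c|^6\log|c|$ is a shift along the Kepler flow, and the term of order $|c|^{14}\log|c|$ is a quadrupole kick $p\mapsto p+s\nabla W(q)$. We show that $h$ is invariant under both. The kicks send $p$ to infinity, where escape is certain.

\section{The configuration of the four-body problem}\label{sec:conf}

\subsection{The primaries and the triple collision manifold}
Put $\sqrt2\,x=r\cos\theta$ and $\sqrt{2m/M}\,y=r\sin\theta$. The force function of the primaries is $V(\theta)/r$, where
\[
\sqrt2\,V(\theta)=\frac1{\cos\theta}+4m\Big(1+\frac2m\sin^2\theta\Big)^{-1/2}.
\]
In McGehee's variables \cite{McG}, $v=r^{1/2}\dot r$, $u=r^{3/2}\dot\theta$ and $dt=r^{3/2}d\tau$, we have
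\begin{equation}\label{eq:McG}
r'=rv,\quad \theta'=u,\quad v'=\tfrac12u^2-r,\quad u'=-\tfrac12uv+V'(\theta),\qquad u^2+v^2=2V-2r .
\end{equation}

We recall some standard facts \cite{Dev,Moe,SM}. After regularization at $\theta=\pm\pi/2$, \eqref{eq:McG} is an analytic flow on a three-manifold with invariant boundary $\cC=\{r=0\}$. The surface $\cC$ describes the zero energy solutions up to scaling, and $v$ increases strictly along its nonconstant orbits. There is a mirror symmetry $(\theta,u)\mapsto(-\theta,-u)$. There is also a time reversal $(u,v)\mapsto(-u,-v)$, which we denote by a star.

The function $V$ has a local maximum at $0$ and minima at $\pm\theta_L$, where $\cos^2\theta_L=M/(2+4m)$. They give the restpoints $E,L_\pm$ with $v>0$, and $E^*,L_\pm^*$ with $v<0$. A solution ends in triple collision exactly when it converges to one of the latter. We write $\rho=\int v\,d\tau$, which equals $\log r$ off $\cC$. In the time $\rho$, the exponents $a$ of a restpoint within $\cC$ solve $a^2+a/2=V''/(2V)$. Since $V''/V$ equals $-7/(1+4m)$ at $0$ and $9/(2M)$ at $\theta_L$, they are
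\begin{equation}\label{eq:exponents}
\begin{aligned}
&\lambda=-\tfrac14+i\omega\ \text{ and }\ \bar\lambda, && \omega^2=\frac7{2(1+4m)}-\frac1{16}, &&\text{at }E,E^*,\\
&-\tfrac14(\sigma+1)\ \text{ and }\ \tfrac14(\sigma-1), && \sigma^2=1+\frac{36}M, &&\text{at }L_\pm,L_\pm^*.
\end{aligned}
\end{equation}

For $m<55/4$, the point $E$ is an attracting focus in $\cC$. Its unstable manifold is Euler's solution $e=\{\theta=u=0\}$, which reaches the size $V(0)<R$ and ends at $E^*$ after a physical time $T_e$. The points $L_\pm,L_\pm^*$ are saddles in $\cC$. The manifolds $W^u(L_\pm)$ and $W^s(L^*_\pm)$ are analytic surfaces transverse to $\cC$.

Let $\alpha_\pm$ be the branch of $W^u(L_\pm)\cap\cC$ that points towards $\theta=0$. On it $v^2>2V(\theta_L)$, so it stays in $|\theta|<\theta_L$ and tends to $E$. To close a cycle we need one more connection:
\begin{equation}\label{eq:C}
\text{one branch $\gamma_+$ of $W^u(L_+^*)$ tends to $E$.}\tag{C}
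\end{equation}
We denote its mirror image by $\gamma_-$. The next lemma is proved in the appendix.

\begin{Lm}\label{Lm:C}
Condition \eqref{eq:C} holds for all sufficiently small $m>0$, and for $10\le m<55/4$.
\end{Lm}

From now on $m<55/4$ is transcendental and satisfies \eqref{eq:C}. In particular $\sigma$ is irrational.

\subsection{The motion of the asteroid}
A \emph{motion} is a continuous path $Q(t)$, $0\le t\le T$, with $r\le R$, that solves \eqref{eq:iso} with energy $-1$ except at finitely many triple collisions. We write concatenations of motions as words. A motion has finitely many collision times $t_0$, double or triple, and near each of them
\begin{equation}\label{eq:speed}
|\dot Q_i(t)|\le C_0|t-t_0|^{-1/3}.
\end{equation}

The time-$T$ map $g_Q$ of \eqref{eq:ast} is defined on an open set and preserves volume. Motions \emph{converge} if their durations converge and the paths, extended by constants, converge uniformly. In that case the maps $g_Q$ and their inverses converge in $C^\infty$ on compact subsets of the limiting domains.

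Let $R_1$ bound all $|Q_i|$ when $r\le R$, and define the open set
\[
\cE=\Big\{|q|>R_1,\ \ \frac{q\cdot p}{|q|}>\Big(\frac{2M}{|q|-R_1}\Big)^{1/2}\Big\}.
\]
We have $\frac{d^2}{dt^2}|q|\ge-M(|q|-R_1)^{-2}$ for $|q|>R_1$. So $\cE$ is forward invariant, and $|q|$ grows at least linearly in it. Hence a solution is hyperbolic in the future if and only if it enters $\cE$.

The next two lemmas are volume estimates in the spirit of \cite{Saa}. Sets of solutions are measured by their initial conditions. Put $d_i=|q-Q_i|$.

\begin{Lm}\label{Lm:defl}
Let \eqref{eq:speed} hold on an interval $I$, and let $N>0$. Consider the solutions that have times $t_1<t_2$ in $I$ with $N\le|p(t_1)|\le2N$ and $|p(t_2)-p(t_1)|\ge N/4$. They form a set of measure at most $C|I|$, where $C$ depends only on $C_0$ and $M$.
\end{Lm}

\begin{proof}
Take the first such $t_2$ after $t_1$, and put $b=B/N^2$. Outside an interval of length $O(N^{-3})$ around $t_0$ we have $|\dot Q_i|\le N/4$. There the component of $q-Q_i$ in the direction of $p(t_1)$ increases at rate at least $N/2$. Thus
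\[
\int_{t_1}^{t_2}\sum m_i\min(d_i^{-2},b^{-2})\,dt\le \frac C{Nb}+\frac C{N^3b^2}\le \frac N8
\]
for a large constant $B$. Therefore the function $\sum m_id_i^{-2}\mathbf 1_{\{d_i<b,\ |p|\le3N\}}$ has time integral at least $N/8$ along the solution. At each time its integral over $\R^6$ is $O(bN^3)=O(N)$. Liouville's theorem and Markov's inequality finish the proof.
\end{proof}

\begin{Lm}\label{Lm:ae}
For every motion $Q$, the domain of $g_Q$ has full measure.
\end{Lm}

\begin{proof}
First consider a compact time interval without collisions of the primaries. Choose smooth, compactly supported $a(q,t)$ and $\psi(q,t)$ that equal $\dot Q_i$ and $(q-Q_i)\cdot\ddot Q_i$ near $Q_i(t)$. Put $J=\frac12|p-a|^2-U+\psi$. Near $Q_i$,
\[
\dot J=-(\partial_tU+\dot Q_i\cdot\nabla U)+(q-Q_i)\cdot\dddot Q_i=O(1).
\]
Elsewhere $|\dot J|\le C(1+|J|)$. So $J$ is bounded along each solution, and a solution can cease to exist only if $\liminf d_i=0$ for some $i$. A solution with $|J|\le N$ then spends a time of order at least $\eps^{3/2}$ in the shell $\{\eps\le d_i\le2\eps,\ |J|\le N\}$, for all small $\eps$. This shell has volume $O(\eps^{5/2})$, so such solutions form a null set.

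Now let $t$ increase to a collision time $t_0$. If $p$ is unbounded, then for each $\delta>0$ the event of Lemma \ref{Lm:defl} occurs in $(t_0-\delta,t_0)$ for all large $N$. By Fatou's lemma these solutions have measure at most $C\delta$, hence zero. If $|p|\le N$, then $q$ converges, and the solution continues unless the limit is some $Q_i(t_0)$. In that case it lies, at time $t_0-\delta$, in a set of volume $O(\delta^3)$. So these solutions also form a null set.
\end{proof}

Write $g=g_e$ for the map along Euler's solution, and let
\[
G=q_2p_3-q_3p_2,\qquad \Omega=\{G\neq0\}.
\]

\begin{Lm}\label{Lm:g}
The map $g$ is an analytic diffeomorphism of $\Omega$.
\end{Lm}

\begin{proof}
Along $e$ the primaries lie on the $q_1$-axis, so $G$ is conserved. The distance $d$ from the asteroid to this axis satisfies $\ddot d\ge G^2/d^3-M/d^2$. Hence $\ddot d$ and $\dot d$ are bounded below on $[0,T_e]$, and $d$ is convex where $d\le G^2/M$. A descent in that region starts at the initial time or at $d=G^2/M$. During it, $\dot d^2/2+G^2/(2d^2)-M/d$ does not increase. So $d$ is bounded away from zero and the solution exists on $[0,T_e]$. The same holds backward in time.
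\end{proof}

\section{The heteroclinic cycle of the primaries}\label{sec:cycle}

\subsection{Solutions close to Euler's}
By Poincar\'e's linearization theorem, there is an odd, real analytic, complex valued coordinate $w(\theta,u)$ near $E$ in $\cC$ such that $dw/d\rho=\lambda w$. Off $\cC$ we get an analytic equation
\begin{equation}\label{eq:w}
r\,\frac{dw}{dr}=\lambda w+O(r|w|),\qquad r\le r_0,\quad |w|\le w_0 .
\end{equation}
Near $E^*$ we use $w(\theta,-u)$, which satisfies the same equation. The cylinders $|w|=w_0$ near $E$ and $E^*$ are the \emph{entrance wall} and the \emph{exit wall}. They are transverse to the flow.

On the section $\{v=0\}$, near the apex of $e$, we use the coordinate $c=(\theta,u)\in\R^2$, and we put $\bar c=(\theta,-u)$. For small $c\ne0$, the solution through $c$ from wall to wall is called an \emph{arch} of \emph{amplitude} $c$. Every point of the entrance wall with small $r>0$ starts an arch.

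By \eqref{eq:w}, $a=r^{-\lambda}w$ satisfies $da/dr=O(|a|)$. The nonlinear part of this equation is $O(r^{-1/4}|a|^2)$, which is integrable in $r$. Therefore there is an isomorphism $\ell:\R^2\to\C$ such that, near $E$,
\begin{equation}\label{eq:ell}
w=r^\lambda\big(\ell c+O(r|c|+|c|^2)\big).
\end{equation}
Near $E^*$ the same holds with $\bar c$. If $w$ and $\bar w$ are treated as independent variables, the estimate remains true for $c\in\C^2$ with $|c|\le c_0r^{1/4}$, where $c_0$ is a small constant. The solution is holomorphic in $c$ there.

Define the \emph{phase} $\varphi(w)=\arg w+4\omega\log|w|\in\R/2\pi\Z$. It is constant along the orbits in $\cC$ near $E$, and it distinguishes them. The mirror symmetry adds $\pi$ to it. So the phases $\varphi_1$ of $\alpha_+$ and $\varphi_2$ of $\gamma_+$ satisfy
\begin{equation}\label{eq:phases}
\varphi_1-\varphi_2\notin\pi\Z .
\end{equation}
By \eqref{eq:ell}, as $c\to0$ an arch meets the two walls at heights $r\asymp|c|^4$, with phases $\varphi_{\rm in}=\varphi(\ell c)+o(1)$ and $\varphi_{\rm out}=\varphi(\ell\bar c)+o(1)$. The maps $c\mapsto\ell c$ and $c\mapsto\ell\bar c$ have opposite orientations. Hence, for continuous lifts of the phases along any arc of arches,
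\begin{equation}\label{eq:sumdiff}
\varphi_{\rm in}+\varphi_{\rm out}=8\omega\log|c|+\mathrm{const}+O(1),\qquad \varphi_{\rm out}-\varphi_{\rm in}=\Delta(c)+o(1).
\end{equation}
Here the $O(1)$ does not depend on the arc, and $\Delta(c)=\varphi(\ell\bar c)-\varphi(\ell c)$. The function $\Delta$ depends only on the line through $c$. It is analytic, and it is nonconstant because its winding number is not zero.

\subsection{Shadowing}
The \emph{good side} of $W^s_{\rm loc}(L_\pm^*)$ is the side that contains $\gamma_\pm$. We transport the two sides along $W^s(L^*_\pm)$ by the flow.

\begin{Def}
A \emph{collision arc} is a continuous arc in $\{r>0\}$ whose initial point lies on $W^s(L_\pm^*)$ and whose other points near it lie on the good side. A \emph{block} is an orbit $b$ in $\{0<r<R\}$ from $L_+$ or $L_-$ to $L_+^*$ or $L_-^*$, such that the nearby orbits of the unstable manifold, on the two sides of $b$, lie on opposite sides of the stable manifold.
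\end{Def}

The following is a version of the symbolic dynamics of \cite{Moe,SM}. We prove it in the form we need.

\begin{Lm}\label{Lm:shadow}
Let the initial point of a collision arc have the motion $Q$, with $r<R$. Let $b_1,\dots,b_k$ be blocks. Then the arc contains collision arcs whose initial points tend to the given one and whose motions converge to $Q\,e\,b_1\,e\,b_2\cdots e\,b_k$.
\end{Lm}

\begin{proof}
By induction it suffices to treat one block $b$, say starting at $L_+$. The arc passes $L^*_\pm$ and follows $\gamma_\pm$. It meets the entrance wall in an arc that ends at a point of $\cC$. By \eqref{eq:sumdiff}, its image in the exit wall is a helix along which $r\to0$ and $\varphi_{\rm out}\to-\infty$. So every interval of the circle $\{r=0\}$ in the exit wall is a limit of subarcs of the helix, with convergence of the endpoints.

The orbit $\gamma_+^*$ goes from this circle to $L_+$. Take coordinates at $L_+$ in which the invariant manifolds are flat, and a small half-cylinder around the stable axis. It meets $W^u(L_+)$ in a half-circle $\Gamma$. Points of the exit wall close to $\gamma_+^*$ reach the half-cylinder close to $\Gamma$. The points of $\cC$ on the two sides of $\gamma^*_+$ arrive near the two ends of $\Gamma$. So we can choose subarcs of the helix whose images converge to $\Gamma$ and run from one end to the other.

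Fix a short interval of $\Gamma$ around $b$, and choose further subarcs converging to it, with convergence of the endpoints. After following $b$, their endpoints lie on opposite sides of the local stable manifold. The part between the last intersection with this manifold and the good endpoint is a collision arc.

Now shrink the interval to $b$ and take a diagonal sequence. The orbits converge to the chain formed by $Q,\gamma_\pm,e,\gamma_+^*,b$. The physical time spent along the connections in $\cC$ tends to zero. Near a restpoint $dt=r^{1/2}dr/v$, so the time spent there with $r\le\eps$ is $O(\eps^{3/2})$. Hence the motions converge to $Q\,e\,b$.
\end{proof}

\subsection{Blocks with two arches}

\begin{Lm}\label{Lm:blocks}
There are a countable family $\cB$ of blocks, of durations at most $3T_e$, and a set $\cP$ of pairs $(c,c')$ with $|c|=1$ and $c'\ne0$, with the following properties.
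\begin{enumerate}
\item[(a)] Some sequence in $\cB$ converges to $e$.
\item[(b)] For each $(c,c')\in\cP$ there is a sequence of blocks in $\cB$, each containing two arches, of amplitudes $c_n$ and then $c_n'$, such that $c_n\to0$ and $(c_n,c_n')/|c_n|\to(c,c')$. The rest of the block has $r=O(|c_n|^4)$ and duration $O(|c_n|^6)$.
\item[(c)] For $j=0$ and for $j=1$ there is a sequence of pairs in $\cP$ along which
\[
\Delta(c)=j\pi+s,\qquad \Delta(c')=\varphi_1-\varphi_2-s',
\]
where $s,s'$ are nonzero and tend to zero, and
\[
\frac{\log|c'|}{\log|s|}\to\frac1{\sigma+1},\qquad \frac{\log|s'|}{\log|s|}\to\frac{\sigma-1}{\sigma+1}.
\]
\end{enumerate}
\end{Lm}

\begin{proof}
Near $\alpha_\pm$, the surface $W^u(L_\pm)$ meets the entrance wall in an analytic curve $\varphi=\varphi_1+j\pi+a(r)$, where $a(0)=0$ and $j=0,1$. Likewise $W^s(L_+^*)$ meets the exit wall in the curve $\varphi=\varphi_1+a(r)$. The first curve is carried to a helix, on which the analytic function $\varphi_{\rm out}-\varphi_1-a(r)$ tends to $-\infty$. So this function crosses $2\pi\Z$ at infinitely many isolated points. They are blocks, and they give (a).

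Next consider the orbit in $\cC$ with exit phase $\varphi_1+s$, where $s$ is small and has the sign of the good side. It passes $L_+^*$, follows $\gamma_+$, and reaches the entrance wall with a phase $\varphi_2+s'$, where $s'\ne0$. Denote the increment of $\rho$ along it by $4\log\kappa(s)$. The exponents \eqref{eq:exponents} of the saddle give
\[
\log|s|\sim(\sigma+1)\log\kappa,\qquad \log|s'|\sim(\sigma-1)\log\kappa\qquad(s\to0).
\]

Fix a compact interval $I$ of such small $s$, with a large difference between the values of $\log\kappa$ at its ends. Take subarcs of the helix that converge to $\varphi_1+I$. Their orbits make a second arch, of amplitude $|c'|\asymp\kappa(s)|c|$, with constants independent of $I$. By \eqref{eq:sumdiff}, $\log|c|$ varies by $O(1)$ on each subarc. So $\log|c'|$ varies by a large amount. By \eqref{eq:sumdiff} again, the second exit phase varies by more than $4\pi$. As before, each subarc therefore contains a block.

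Pass to a subsequence along which $s$ and $(c_n,c_n')/|c_n|$ converge, and put the limiting pair in $\cP$. Before, between and after the arches we have $r=O(|c_n|^4)$. The part between the arches takes a bounded regularized time, and on the other two parts $|v|$ is bounded below. This gives (b). Doing this for $j=0,1$ and for a sequence of intervals $I$ tending to $0$ gives (c). We discard the finitely many blocks of each sequence that violate the bounds on size or duration.
\end{proof}

We use (c) only through the following consequence.

\begin{Lm}\label{Lm:poly}
Let $D,D'$ be homogeneous polynomials on $\R^2$ of the same degree $d\ge1$, not both zero. Suppose that $D(c)+D'(c')=0$ on $\cP$. Then $\Delta\in\pi\Z$ on every line of zeros of $D$, while $D'$ vanishes on a line where $\Delta\notin\pi\Z$.
\end{Lm}

\begin{proof}
Fix $j$. Along a subsequence in Lemma \ref{Lm:blocks}(c), $c\to c_*$ and $c'/|c'|\to c_*'$. Neither limit is attained, since $s,s'\neq0$. A nonzero homogeneous polynomial has finitely many zeros on the unit circle, so both $D$ and $D'$ are nonzero.

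Let $n\ge0$ and $k\ge1$ be the orders of vanishing of $D$ and of $\Delta-\Delta(c_*)$ at $c_*$ on the circle. Define $n',k'$ in the same way for $D'$ and $c_*'$. Taking logarithms in $|D(c)|=|D'(c')|$ gives
\[
(\sigma+1)\frac nk=d+(\sigma-1)\frac{n'}{k'} .
\]
Since $\sigma$ is irrational, $n/k=n'/k'=d/2$. So $D$ vanishes to order at least $d/2$ on a line with $\Delta=0$ and on a line with $\Delta=\pi$. It can have no other zeros. Also $D'(c_*')=0$, and $\Delta(c_*')\notin\pi\Z$ by \eqref{eq:phases}.
\end{proof}

\section{The effect of an arch on the asteroid}\label{sec:exp}

For an analytic function $\psi$ near $E$ in $\cC$, let $[\psi]_j$ be the coefficient of $(w\bar w)^j$ in its Taylor series. Put
\[
A_j=[1/v]_j,\qquad \Lambda=\log(1/|c|),\qquad r_c=(2|c|/c_0)^4.
\]

\begin{Lm}\label{Lm:log}
For $0<r\le r_1$, let $f(r,c)$ be holomorphic in $|c|\le c_0r^{1/4}$. Suppose that $f=\psi(r^\lambda\ell c)+O(r^{1/4})$ uniformly there, where $\psi$ is analytic in $(w,\bar w)$. Then for real $c\to0$,
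\[
\int_{r_c}^{r_1}r^{j/2-1}f(r,c)\,dr=P(c)+4[\psi]_j\,|\ell c|^{2j}\Lambda+O(|c|^{2j}),
\]
where $P$ is a polynomial.
\end{Lm}

\begin{proof}
By Cauchy's estimates, the homogeneous part $f_k$ of degree $k$ in $c$ is $O(|c|^kr^{-k/4})$. For $k<2j$, its contribution over $(0,r_1)$ converges and is a polynomial, and its contribution over $(0,r_c)$ is $O(|c|^{2j})$. For $r\ge r_c$, the sum of the terms with $k>2j$ is $O((|c|r^{-1/4})^{2j+1})$, which contributes $O(|c|^{2j})$. Finally, if $\psi=\sum\psi_{ab}w^a\bar w^b$, then
\[
r^{j/2}f_{2j}=\sum_{a+b=2j}\psi_{ab}(\ell c)^a(\overline{\ell c})^b\,r^{i\omega(a-b)}+O(|c|^{2j}r^{1/4}).
\]
Integrate against $dr/r$. The term $a=b$ gives the logarithm, and the others give $O(|c|^{2j})$.
\end{proof}

The center of mass is at the origin, so for $q\ne0$ and small $r$,
\[
U=\frac M{|q|}+r^2U_2(q,\theta)+O(r^3),\qquad U_2=\tfrac12\big(\cos^2\theta\,\partial_{q_1}^2+\sin^2\theta\,\partial_{q_2}^2\big)\frac1{|q|}.
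\]
Let $X=(p,-Mq/|q|^3)$ be the Kepler vector field. Its flow $K^t$ is complete on $\Omega$. Define
\begin{equation}\label{eq:Y}
Y=(0,\nabla W(q)),\qquad W=[U_2/v]_7=\tfrac12\big(A'\partial_{q_1}^2+A''\partial_{q_2}^2\big)\frac1{|q|}.
\end{equation}
The constants $A',A''$ are real, and $A'+A''=A_7$.

Let $\Phi_c$ be the map of the asteroid along an arch of amplitude $c$. We allow the arch to be extended at either end by a piece of motion with $r=O(|c|^4)$ and duration $O(|c|^6)$. With this convention, the blocks of Lemma \ref{Lm:blocks}(b) have $g_b=\Phi_{c_n'}\circ\Phi_{c_n}$.

\begin{Lm}\label{Lm:exp}
We have $\Phi_c=K^{T^+}\circ\Psi_c\circ K^{T^-}$, where the numbers $T^\pm$ do not depend on $z$ and, uniformly on compact subsets of $\Omega$,
\begin{align*}
T^-&=P^-(c)+4A_3|\ell c|^6\Lambda+O(|c|^6),\qquad T^+=P^+(c)+4A_3|\ell\bar c|^6\Lambda+O(|c|^6),\\
\Psi_c&=g+P(c,\cdot)+4\Lambda\big(|\ell c|^{14}\,Dg\,Y+|\ell\bar c|^{14}\,Y\circ g\big)+O(|c|^{14}).
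\end{align*}
Here $P^\pm$ and $P$ are polynomials in $c$ without constant term, and the coefficients of $P$ are analytic in $z$.
\end{Lm}

\begin{proof}
Put the apex at $t=0$, and write the two end times as $\pm(T_e/2+T^\pm)$. Let the state of the asteroid at $t=0$ range over a compact subset of $\Omega$, and follow it backward. Fix a small $r_1$. The time $t_1$ at which $r=r_1$, and the state $z(t_1)$, are analytic in $c$ and in $z(0)$.

For $r<r_1$ we use $r$ as the independent variable and write $z(t)=K^{t-t_1}(\zeta)$. Then
\[
\frac{dt}{dr}=\frac{r^{1/2}}v,\qquad \frac{d\zeta}{dr}=r^{5/2}\Big(\frac1v\,\big(DK^{t-t_1}(\zeta)\big)^{-1}\big(0,\nabla U_2(q,\theta)\big)+O(r)\Big).
\]
By the proof of Lemma \ref{Lm:g}, $q$ stays away from the axis. If $r_1$ and $c_0$ are small, the solutions are holomorphic in $|c|\le c_0r^{1/4}$. Since $w=O(|c|r^{-1/4})$, Gronwall's inequality shows that $t-t_1$ and $\zeta$ differ from their values at $c=0$, $r=0$ by $O(|c|+r^{3/2})=O(r^{1/4})$. By \eqref{eq:ell}, $w=r^\lambda\ell c+O(r^{1/4})$. So Lemma \ref{Lm:log} applies, with $j=3$ for $t$ and $j=7$ for $\zeta$.

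The part of the motion before $r=r_c$ changes $t$ by $O(|c|^6)$, and it changes $\zeta$ by $O(|c|^8\cdot|c|^6)$. This proves the formula for $T^-$. Applying $K^{-T_e/2-t_1}$, which is analytic in $c$, to the resulting $\zeta$ gives
\[
K^{T^-}\big(z(-T_e/2-T^-)\big)=z_*+\tilde P(c,z(0))-4\Lambda|\ell c|^{14}Y(z_*)+O(|c|^{14}).
\]
Here $z_*$ is the initial state for $c=0$, and $\tilde P$ is a polynomial in $c$ without constant term. The second half of the arch gives the same formula for $K^{-T^+}(z(T_e/2+T^+))$, with $\bar c$ in place of $c$, the final state in place of $z_*$, and the opposite sign of the logarithmic term. Invert the first expansion and compose it with the second.
\end{proof}

\section{Nondegeneracy and the proof of the theorems}\label{sec:proof}

\subsection{Verification of nondegeneracy}

\begin{Lm}\label{Lm:res}
For every $j\ge1$ we have $A_j\ne0$.
\end{Lm}

\begin{proof}
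Near $E$ in $\cC$ put $\eta=u/v$ and $\nu=v/v(E)$. In the time $\rho$ the vector field is
\[
Z=\eta\,\partial_\theta+(1+\eta^2)\Big(\frac{V'}{2V}-\frac\eta2\Big)\partial_\eta,\qquad\text{and}\qquad \nu^2=\frac{V/V(0)}{1+\eta^2}.
\]
Let $\mathcal J$ be the space of $2j$-jets of functions of $(\theta,\eta)$ at $0$. We have $Z(w^a\bar w^b)=(a\lambda+b\bar\lambda)w^a\bar w^b$, so the image of $Z+j/2$ on $\mathcal J$ is the hyperplane $[\,\cdot\,]_j=0$. Thus $A_j\ne0$ if and only if
\begin{equation}\label{eq:span}
\operatorname{Im}(Z+j/2)+\R\,\nu^{-1}=\mathcal J .
\end{equation}
This is a full rank condition on a matrix with entries in $\mathbb Q(m)$. As our $m$ is transcendental, it suffices to check \eqref{eq:span} for one real value of $m$, which need not be positive.

Take $1+4m=\delta^2$ with $\delta\to0$, and put $\theta=\delta\vartheta$. As jets, $V/V(0)=1+n+O(\delta^2)$, where $n=-\frac72\vartheta^2$. Therefore $Z=\delta^{-1}Z_0+Z_1+O(\delta)$, with
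\[
Z_0=\eta\,\partial_\vartheta+\frac{(1+\eta^2)\,n'}{2(1+n)}\,\partial_\eta,\qquad Z_1=-\tfrac12\eta(1+\eta^2)\,\partial_\eta .
\]
Let $\nu_0^2=(1+n)/(1+\eta^2)$ and $J=1-\nu_0^2$. Direct computation gives
\[
Z_0J=0,\qquad Z_1J=-\nu_0^2\eta^2,\qquad Z_0(\nu_0^2\vartheta\eta)=2\nu_0^2\eta^2-J .
\]
Hence $Z_1J^k\equiv-\frac k2J^k$ modulo $\operatorname{Im}Z_0$. The linear part of $Z_0$ is an elliptic rotation that preserves the quadratic part of $J$. By induction on the degree, $\mathcal J$ is spanned by $\operatorname{Im}Z_0$ and $1,J,\dots,J^j$.

Suppose that \eqref{eq:span} fails for a sequence $\delta\to0$. Choose unit covectors that annihilate its left side, and let $\mu$ be a limit of them. Then $\mu$ vanishes on $\operatorname{Im}Z_0$. Testing on $(Z+j/2)J^k$ gives $(j-k)\mu(J^k)=0$. Finally $\mu((1-J)^{-1/2})=0$, and all Taylor coefficients of $(1-J)^{-1/2}$ in $J$ are nonzero. So $\mu(J^j)=0$ as well, and $\mu=0$, a contradiction.
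\end{proof}

\begin{Lm}\label{Lm:forms}
The quadratic forms $|\ell c|^2$ and $|\ell\bar c|^2$ are not proportional.
\end{Lm}

\begin{proof}
Along $e$ put $\xi=v(E)\tau/2$. Then $v=-v(E)\tanh\xi$ and $r=V(0)/\cosh^2\xi$. With $\theta=f\sqrt{\cosh\xi}$, the linearized equation for $\theta$ becomes
\[
f''+\Big(4\omega^2+\frac3{4\cosh^2\xi}\Big)f=0 .
\]
Up to a common factor, $|\ell c|$ and $|\ell\bar c|$ are the amplitudes of $f$ at $-\infty$ and $+\infty$. If the forms were proportional they would be equal, as one sees by exchanging $c$ and $\bar c$. Every real solution would then have the same amplitude at both ends, so the potential would be reflectionless. But its transmission probability is $\tanh^2(2\pi\omega)<1$; see \cite[\S25, Problem 4]{LL}.
\end{proof}

\subsection{Invariant functions}

\begin{Prop}\label{Prop:inv}
Let $h\in L^\infty(\R^6)$ satisfy $h\circ g=h$ and $h\circ g_b=h$ almost everywhere, for all $b\in\cB$. Then $Xh=Yh=0$ in $\Omega$, in the sense of distributions.
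\end{Prop}

\begin{proof}
For $\chi\in C_c^\infty(\Omega)$ put $\delta(\Phi;\chi)=\int h\,(\chi\circ\Phi-\chi)\,dz$. Since $\delta(g;\chi)=0$, Lemma \ref{Lm:exp} and Taylor's formula give
\begin{equation}\label{eq:defect}
\delta(\Phi_c;\chi)=\sum_{d=1}^5D^d_\chi(c)+\Lambda D^6_\chi(c)+O(|c|^6).
\end{equation}
Each $D^d_\chi$ is a homogeneous polynomial of degree $d$ that depends linearly and continuously on $\chi$. The error is uniform on bounded subsets of $C^\infty_c(\Omega)$. The last coefficient is
\[
D^6_\chi(c)=4A_3\Big(|\ell c|^6\int h\,X(\chi\circ g)\,dz+|\ell\bar c|^6\int h\,X\chi\,dz\Big).
\]

We claim that all the $D^d_\chi$ vanish. Otherwise let $d$ be the least degree for which some $D_\chi^d$ is nonzero. For the blocks of Lemma \ref{Lm:blocks}(b) with large $n$, invariance gives
\begin{equation}\label{eq:cocycle}
0=\delta(g_b;\chi)=\delta(\Phi_{c_n};\chi\circ\Phi_{c_n'})+\delta(\Phi_{c_n'};\chi),
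\end{equation}
and $\chi\circ\Phi_{c_n'}\to\chi\circ g$ in $C_c^\infty(\Omega)$. Divide by $|c_n|^d$, and also by $\log(1/|c_n|)$ if $d=6$. In the limit,
\[
D^d_{\chi\circ g}(c)+D^d_\chi(c')=0\qquad\text{for all $(c,c')\in\cP$ and all $\chi$.}
\]
Take $\chi$ with $D^d_\chi\ne0$. By Lemma \ref{Lm:poly}, $D^d_\chi$ vanishes on a line with $\Delta\notin\pi\Z$. The same lemma, applied to the identity for $\chi\circ g^{-1}$, says that it vanishes on no such line. This contradiction proves the claim.

By Lemmas \ref{Lm:res} and \ref{Lm:forms}, $D^6_\chi=0$ implies $\int h\,X\chi\,dz=0$. The field $X$ is divergence free, so $Xh=0$, and $h$ is invariant under the Kepler flow.

Consequently $\delta(\Phi_c;\chi)=\delta(\Psi_c;\chi\circ K^{T^+})$, where $T^+\to0$. By Lemma \ref{Lm:exp}, $\delta(\Psi_c;\chi)$ has an expansion like \eqref{eq:defect}, with $14$ in place of $6$. Its logarithmic coefficient is
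\[
4\Big(|\ell c|^{14}\int h\,Y(\chi\circ g)\,dz+|\ell\bar c|^{14}\int h\,Y\chi\,dz\Big).
\]
Rewrite \eqref{eq:cocycle} in terms of $\Psi_{c_n}$ and $\Psi_{c_n'}$. The test functions still converge to $\chi\circ g$ and $\chi$, so the same argument shows that all coefficients vanish. Lemma \ref{Lm:forms} gives $Yh=0$.
\end{proof}

\subsection{Random sequences of blocks}

\begin{Prop}\label{Prop:word}
There is a sequence $b_1,b_2,\dots$ in $\cB$ such that, along $e\,b_1\,e\,b_2\cdots$, almost every solution of \eqref{eq:ast} enters $\cE$.
\end{Prop}

\begin{proof}
Choose the $b_i$ independently, giving each $b\in\cB$ a probability $\beta_b>0$. By Lemma \ref{Lm:ae}, for almost every $z$ the solution exists for all time, for all choices. Let $h(z)$ be the probability that it never enters $\cE$. By Fubini's theorem it suffices to show that $h=0$ almost everywhere. With $F_b=g_b\circ g$ we have $h=\sum\beta_b\,h\circ F_b$, and therefore
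\begin{equation}\label{eq:var}
\sum\beta_b\,(h\circ F_b-h)^2=\sum\beta_b\,h^2\circ F_b-h^2 .
\end{equation}
Let $H=|p|^2/2-M/|q|$. For large $\varrho$ put $\eta=\varrho^{-2}$ and $B=\{|q|\le\varrho\}\cup\{H\le-\eta\}$.

\emph{Step 1: $B\cap\{h>0\}$ has finite measure.} The set $\{H\le-\eta\}$ has finite volume. Let $|q|\le\varrho$ and $N\le|p|\le2N$, with $N$ large. If $p$ changes by less than $N/4$ during the time $10\varrho/N$, the solution enters $\cE$. By Lemma \ref{Lm:defl}, the remaining points have measure $O(\varrho/N)$. Now sum over dyadic $N$.

\emph{Step 2: $(F_bB\setminus B)\cap\{h>0\}$ has measure $O(1/\varrho)$, uniformly in $b$.} For $|q|\ge\varrho$ we have $|\dot H|\le C|p||q|^{-4}$. Suppose that a solution has $|q|=\varrho$, $q\cdot p\ge0$ and $H\ge\eta$ at some time, which we call $t=0$. As long as $H\ge\eta/2$,
\[
\frac{d^2}{dt^2}\frac{|q|^2}2=2H+\frac M{|q|}+O(|q|^{-3})\ge\eta,\qquad\text{so}\qquad |q|^2\ge\varrho^2+\eta t^2 .
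\]
When $H\le\eta$ we have $|p|=O(\varrho^{-1/2})$. So the total loss of $H$ in the range $[\eta/2,\eta]$ is $O(\varrho^{-5/2})<\eta/2$. Thus the solution is hyperbolic whatever the primaries do, and $h=0$ at its endpoint.

Any other solution leaves $B$ through $\{|q|=\varrho,\ |H|\le\eta\}$ or through $\{|q|\ge\varrho,\ H=-\eta\}$. On both sets $|p|^2=O(1/|q|)$. The flux of volume through the first is $O(\varrho^2\cdot\eta/\varrho)=O(1/\varrho)$. The flux through the second is $O(\int_{|q|\ge\varrho}|q|^{-5}dq)=O(\varrho^{-2})$. Since $e\,b$ lasts at most $4T_e$, the claim follows.

\emph{Step 3: $h$ is invariant.} Integrate \eqref{eq:var} over $B$. By Steps 1 and 2 and preservation of volume, the result is at most $C/\varrho$. Letting $\varrho\to\infty$, we get $h\circ g_b\circ g=h$ for every $b\in\cB$. The family $\cB$ contains sequences converging to $e$ and to $e\,e$. Testing against $C_c^\infty(\Omega)$, we obtain $h\circ g^2=h=h\circ g^3$. Hence $h\circ g=h$, and then $h\circ g_b=h$.

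\emph{Step 4: $h=0$.} By Proposition \ref{Prop:inv}, $Yh=0$. So for each $s$,
\[
h(q,p+s\nabla W(q))=h(q,p)
\]
for almost all $(q,p)$ such that the segment between these two points lies in $\Omega$. The function $G$ is affine in $s$. Thus for $(q,p)\in\Omega$ one of the half-lines $s\geq0$, $s\leq0$ lies entirely in $\Omega$.

By \eqref{eq:Y} and Lemma \ref{Lm:res}, $W$ is a nonzero harmonic function, homogeneous of degree $-3$. It is not radial, so for almost every $q$ the vectors $q$ and $\nabla W(q)$ are independent. The line through $q$ with direction $\nabla W(q)$ then misses the origin, where all the primaries are at $t=0$. For large $|s|$, the asteroid with velocity $p+s\nabla W(q)$ follows this line closely and enters $\cE$ within a time $O(1/|s|)$. So $h$ vanishes far along the half-line. Letting $s$ run through the integers, we conclude that $h=0$ almost everywhere.
\end{proof}

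\begin{proof}[Proof of Theorems \ref{Thm:main} and \ref{Thm:generic}]
Let $S$ be either the regularized energy level or the zero velocity curve $\{u=v=0\}$. Call a point \emph{good} if it is the initial point of a collision arc in $S$ and its motion has $r<R$. Let $\cX$ be the closure of the good points in $S$. It is a Baire space.

If $S$ is the energy level, then $\cX=\cX_R$. Indeed, every point of $W^s(L_\pm^*)\setminus\cC$ starts a collision arc, and the points of $e$ are limits of good points by Lemma \ref{Lm:blocks}(a). If $S$ is the zero velocity curve, it contains the points $c=(\theta,0)$, along which $\varphi_{\rm out}\to-\infty$ as $\theta\to0$. So it crosses $W^s(L_+^*)$ infinitely often, and $\cX$ is not empty.

Let $O_n\subset\cX$ be the set of states with the following property. There is $T>n$ such that the primaries have no triple collision on $[0,T]$, and all points of $\{|z|\le n\}$ outside a set of measure less than $1/n$ are carried into $\cE$ at time $T$. This can be witnessed by a compact set of asteroids, so $O_n$ is open.

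To see that $O_n$ is dense, let $Q$ be the motion of a good point, and take the sequence of Proposition \ref{Prop:word}. By Lemma \ref{Lm:ae} and preservation of volume, almost every asteroid enters $\cE$ along $Q\,e\,b_1\,e\,b_2\cdots$. Choose $T>n$ and a compact subset of $\{|z|\le n\}$, with complement of measure less than $1/n$, that is carried into $\cE$ at time $T$. Apply Lemma \ref{Lm:shadow} to an initial word of duration greater than $T$. It gives good points in $O_n$ arbitrarily close to the given one.

Hence $\bigcap O_n$ is residual in $\cX$. Each of its points has a motion defined for all $t\geq0$, with $r\le R$, along which almost every asteroid enters $\cE$. This proves Theorem \ref{Thm:generic}.

Now let $S$ be the zero velocity curve. By Lemma \ref{Lm:shadow}, $\cX$ has no isolated points, so $\bigcap O_n$ is uncountable. For its points $Q(-t)=Q(t)$, so the map $(q,p)\mapsto(q,-p)$ exchanges the past and the future. Entering $\cE$ is an open condition. This proves Theorem \ref{Thm:main}.
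\end{proof}

\appendix
\section{Proof of Lemma \ref{Lm:C}}

The connections on $\cC$ were studied in \cite{Dev,Moe,Simo}, partly by numerical integration. We give direct estimates for the masses that we use.

\subsection{A light planet}
Consider first $m=0$. At zero energy $\dot x^2=1/(2x)$, and we let the stars collide at $t=0$. For $t>0$ put $\xi=y/x$ and $k=dy/dx$. In the time $\log x$,
\[
\xi'=k-\xi,\qquad k'=k/2-4\xi(1+\xi^2)^{-3/2}.
\]
This is a damped motion in the potential $-\xi^2/4-4(1+\xi^2)^{-1/2}$, with the sink $E$ at $\xi=0$ and the saddles $L_\pm$ at $\xi=\pm\sqrt3$. Every orbit tends to a restpoint or \emph{escapes}, meaning that it moves outward at some point with $|\xi|>\sqrt3$. Escape and convergence to $E$ are open conditions. Let $y_a$ be the solution with $y(0)=-1$ and $\dot y(0)=a$. Note that $y_a(-t)=y_{-a}(t)$.

\emph{Step 1: $y_0$ tends to $E$.} Put $P=\xi^2+8(1+\xi^2)^{-1/2}$ and $I=P-(k-\xi)^2$. As long as $k>\xi$,
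\[
dI/d\xi=k=\xi+\sqrt{P-I}.
\]
For $y_0$ we have $I\to0$ as $\xi\to-\infty$. The right side decreases in $I$, so an inequality $I\ge\tilde I$ persists if
\begin{equation}\label{eq:sub}
(\tilde I')^2-2\xi\tilde I'+\tilde I\le8(1+\xi^2)^{-1/2}.
\end{equation}
We use three such functions.

For $\xi=-\cot\psi\le0$, put $S=\sin\psi$, $C=\cos\psi$ and $\tilde I=2\psi+\frac23S-\frac29S^3$. Then \eqref{eq:sub} reads
\[
S^3\big(2+\tfrac23C^3\big)^2+4C+\tfrac43C^4+2\psi/S+\tfrac49+\tfrac29C^2\le8 .
\]
We have $S^3\le(1-C^2)(1-C^2/2)$. Also $\psi/S\le1+\frac13(1-C)+\frac14(1-C)^2$, because the series of $\psi/S$ in $1-C$ has positive coefficients and $\frac\pi2-\frac43<\frac14$. After these substitutions, the right side minus the left side is $(1-C)/18$ times
\[
(7-35C+44C^2)+16C^2(1-C^2)^2+4C^3(3-4C+4C^2)+8C^5(1-C^2)+4C^8+4C^9>0 .
\]
Thus $I(0)\ge\pi+\frac49>3.58$.

On $[0,\frac12]$ take $\tilde I=3.58+2.1\xi$. Then \eqref{eq:sub} follows from $7.99-2.1\xi\le8-4\xi^2$. So $I(\frac12)\ge4.63$, if the orbit gets that far.

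On $[\frac12,\sqrt3]$ take $\tilde I=7-\sqrt3\,\eps-\eps^2/6$ with $\eps=\sqrt3-\xi$, so that $\tilde I(\frac12)<4.62$. Now \eqref{eq:sub} says that
\[
F=8(1+\xi^2)^{-1/2}-4-\sqrt3\,\eps-\tfrac{11}{18}\eps^2\ge0 .
\]
This holds because $F(\frac12)>0$, $F(\sqrt3)=F'(\sqrt3)=0$, and $F''$ changes sign exactly once, from negative to positive.

Since $P(\sqrt3)=7$, no orbit with $I(\frac12)>4.62$ crosses $\xi=\sqrt3$ before turning. These orbits form an open set, so none of them is the separatrix that enters $L_+$ monotonically. Along $y_0$ we have $k>0$ while $\xi\le0$. Hence $y_0$ turns at some $\xi\in(0,\sqrt3)$. It is then trapped in the well and tends to $E$.

\emph{Step 2: the connection.} Let $-b$ be the supremum of those $a$ for which $\xi<-\sqrt3$ for all $t>0$. The solution $y_{-b}$ stays in this region and tends to $L_-$. Along it $\ddot y>0$ and $\dot y\to0$, so $\dot y<0$ and $b>0$.

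We claim that $y_b$ escapes. The energy $\dot y^2/2-2(x^2+y^2)^{-1/2}$ has derivative $2x\dot x(x^2+y^2)^{-3/2}$, and it tends to zero along orbits that converge to a restpoint. The solutions $y_{\pm b}$ start with equal energies. While $|y_b|<|y_{-b}|$, the excess energy of $y_b$ increases, and $\dot y_b>|\dot y_{-b}|$. If this lasts forever, the limiting energy of $y_b$ is positive. Otherwise $y_b$ reaches $|y_{-b}|>\sqrt3\,x$, so it has crossed $\xi=\sqrt3$ outward. In both cases it escapes.

Let $a>0$ be the least number for which one of $y_{\pm a}$ does not tend to $E$. Neither of them escapes, so at least one tends to a saddle. The saddles have two mirror pairs of stable branches, so at most two parameter values lead to a saddle, and $-b$ is one of them. If both $y_{\pm a}$ tended to saddles we would have $a=b$, contrary to the claim. So exactly one does. Up to the symmetries, this is an orbit from $L_+^*$ to $E$.

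The zero energy equations in $(\xi,k)$, and the regularized passage through the double collision, depend smoothly on $m$ at $m=0$. A separatrix that falls into a sink persists. So \eqref{eq:C} holds for small $m>0$.

\subsection{The range $10\le m<55/4$}
On $\cC$ put $\nu=v/v(L_+)$ and $\mathcal V=V/V(\theta_L)\ge1$. While $|\nu|<1$, the angle $\theta$ runs back and forth between $\pm\pi/2$. Unfold it to an increasing variable, extending $\mathcal V$ with period $\pi$. Then
\[
d\nu/d\theta=\tfrac12\sqrt{\mathcal V-\nu^2}.
\]
We follow the branch that leaves $(\theta_L,-1)$, and first show that $\nu(\pi)<0$.

Since $\cos^2\theta_L\le2/7$, we have $s_L=\pi/2-\theta_L<0.57$. Write $|\theta-\pi/2|=s_L\xi^2$ with $0\le\xi\le1$. The second term of $V$ decreases on $[0,\pi/2]$, and $\sqrt2\,V(\theta_L)=(1+2m)/\cos\theta_L$. Hence $\mathcal V-1\le(\xi^{-2}-1)/21$, and
\[
|d\nu/d\xi|\le0.57\big((1-\xi^2)/21+(1-\nu^2)\xi^2\big)^{1/2}.
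\]
On $[\theta_L,\pi/2]$ the bound $1+\nu\le0.19(1-\xi)$ persists, since it makes the right side at most $0.57(\frac1{21}+0.38\cdot\frac4{27})^{1/2}<0.19$. On $[\pi/2,\pi-\theta_L]$, while $\nu\le-\frac12$, we may replace $1-\nu^2$ by $\frac34$. The resulting function of $\xi$ is convex, and the trapezoidal rule with nodes $0,\frac12,1$ shows that its integral is less than $0.29$. So $\nu(\pi-\theta_L)<-0.52$. The remaining interval has length $\theta_L<\pi/3$, and on it $\mathcal V\le\mathcal V(0)<2\cos\theta_L<1.04^2$. Thus $\arcsin(\nu/1.04)$ starts below $-\pi/6$ and gains less than $\pi/6$. So $\nu(\pi)<0$.

The reflected graph $-\nu(2\pi-\theta)$ is a stable branch of the saddle at $(2\pi-\theta_L,1)$. It lies above our branch at $\theta=\pi$, so $\nu<1$ up to and including $\theta=2\pi-\theta_L$. On the other hand $d(\arcsin\nu)/d\theta>\frac12$ almost everywhere, so $\nu$ reaches $1$ before $\theta=2\pi+\theta_L$. At that moment the true angle lies in $(-\theta_L,\theta_L)$. From then on $v^2>2V(\theta_L)$, so the orbit stays in this interval and tends to $E$. \qed

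\end{document}
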